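\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\e}{\mathsf{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\title{\bf Asymptotic Completeness of the $\phi^4$ Quantum Field Theory in Three Space-Time Dimensions}
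\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The weakly coupled $\phi^4_3$ theory, without cutoffs, is shown to be asymptotically complete at all energies: its Hilbert space is the Fock space of its stable particles, and its scattering matrix is unitary. The same is true of every rotation invariant continuum limit in the high temperature phase. The proof combines a propagation estimate, which separates a state into parts moving at different velocities, with a dimension-free theorem on polynomial approximation for ferromagnetic measures.
\end{abstract}

\section{Introduction}

This paper concerns the long-time behavior of the $\phi^4$ quantum field theory on three-dimensional Minkowski space. We prove {\em asymptotic completeness}: every state, however large its energy, is a superposition of states that consist of freely moving stable particles as $t\to\pm\infty$.

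We start from an idea of Fr\"ohlich, Griesemer and Schlein \cite{FGS}. They construct asymptotic photon fields on states of which little is known beyond an energy bound. A {\em propagation estimate} keeps the charges out of the range of $x/t$ occupied by the photons, the interaction between the two dies out, and Cook's argument applies. In a massive theory no velocity is reserved in this way. However, a state of energy $E$ should occupy at most $E/m$ places, where $m$ is the mass gap. Most lines in the plane of velocities should therefore be empty. We show that a state splits along an empty line into two independent states of lower energy, and that a state which cannot be split is a single particle.

The question of completeness is as old as the Haag--Ruelle theory \cite{Ru,Jo}. It is not decided by the axioms \cite{HS}. Published results on interacting models concern two space-time dimensions. They cover the two- and three-particle regions of weakly coupled $P(\phi)_2$ models \cite{SZ,CD}, and integrable models, which have no particle production \cite{Le}. Dybalski and G\'erard \cite{DyG} brought propagation estimates into local field theory and obtained a criterion for completeness in terms of asymptotic detectors, leaving its verification in models open; see also \cite{Kr}. For $\phi^4_3$ the Wightman axioms \cite{FO,MS} and the existence of an isolated mass shell \cite{Bur} date from the 1970s. To our knowledge, completeness has not been proven for any interacting local field in more than two space-time dimensions.

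Two tasks have to be carried out. We must show that a state of bounded energy is a superposition of a {\em bounded number of local excitations}, with square summable coefficients (Section \ref{sec:model}). And we must deduce from this a propagation estimate which tolerates particle production and unknown bound states (Theorem \ref{thm:prop}).

We now define the model. Let $\T=\eps\Z^3/\ell\Z^3$, where $1/\eps$ and $\ell/4$ are positive integers, and write $\int$ for $\eps^3\sum$. For $\lambda>0$ and $\sigma\in\R$ consider the probability measure with density proportional to
\begin{equation}\label{eq:model}
\exp\Big(-\int_\T \tfrac12\ph(-\Delta)\ph+\tfrac\lambda4\ph^4+\tfrac12(\sigma+c_\eps)\ph^2\Big),
\qquad c_\eps=-3\lambda C(0)+6\lambda^2\int C^3,
\end{equation}
where $C$ is the kernel of $(1-\Delta)^{-1}$. We assume:
\begin{itemize}
\item[(H1)] The susceptibility $\int\Ex[\ph(0)\ph(z)]\,dz$ is bounded uniformly in $\eps$ and $\ell$.
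\item[(H2)] Along some sequence $\eps\to0$, $\ell\to\infty$ the moments converge, as distributions, to a rotation invariant limit.
\end{itemize}
Condition (H1) defines the high temperature phase. {\em Both conditions hold if $\sigma\geq\sigma_0(\lambda)$}, which by scaling is the regime of weak coupling. For (H1) see \cite{BFS,BD}. For (H2), the lattice measures on a torus converge to the continuum measure \cite{HM}, whose infinite volume limit is unique and Euclidean invariant \cite{DHYZ}; the classical construction is in \cite{FO,MS,Pa}.

The limit defines a Wightman field \cite{OS} on a Hilbert space $\H$, with vacuum $\Omega$ and mass operator $M$. Let $\h$ be the closed span of the eigenvectors of $M$ in $\Omega^\perp$, that is, the space of all stable particles. Let $\F(\h)$ be the bosonic Fock space over $\h$.

\begin{theorem}\label{thm:main}
Assume (H1) and (H2). Then the Haag--Ruelle wave operators $W_\pm:\F(\h)\to\H$ exist and are unitary. In particular, the weakly coupled $\phi^4_3$ theory is asymptotically complete.
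\end{theorem}

{\em Remarks.} 1) The wave operators are defined in Theorem \ref{thm:abstract}. The coupling is fixed and the energy is arbitrary.

2) It follows that $W_+^*W_-$ is unitary and that $M$ has no singular continuous spectrum.

3) We do not determine the list of stable particles. Bound states and embedded mass shells, if there are any, are part of $\h$. Outside weak coupling, rotation invariance is an assumption.

To explain the propagation estimate, consider classical particles on a line with energies $E_j$, momenta $p_j$ and velocities $\dot x_j=p_j/E_j$. Let them collide, merge and decay in any way that conserves energy and momentum. With $y_j=x_j/t$, put
\[
Q_f=\sum_j E_jf(y_j)+f'(y_j)(p_j-y_jE_j).
\]
Collisions do not change $Q_f$, and between collisions
\[
t\,\dot Q_f=\sum_jE_jf''(y_j)(\dot x_j-y_j)^2 .
\]
For convex $f$ the bounded quantity $Q_f$ thus increases, and the distribution of energy over $x/t$ converges. In the field theory the particles are replaced by clusters. Each cluster adds its internal pressure to the right side, and we shall prove that this pressure is nonnegative on time average.

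The scheme has its roots in $N$-body theory \cite{SS}. We borrow the convex observables of Graf \cite{Gr}, the asymptotic velocity of Derezi\'nski \cite{De}, the wave operators of Deift and Simon \cite{DS}, and the inductive approach to Mourre's estimate of \cite{FH}. Our cutting maps imitate those of \cite{DeG}. That polynomials of degree $n$ span the states below the $(n+1)$-particle threshold was found in \cite{GJS} for $P(\phi)_2$, with a coupling that is small depending on $n$. Our substitute rests on Eldan's stochastic localization \cite{El} and the Ding--Song--Sun inequality \cite{DSS}. In the language of the Polchinski flow, these two were combined by Bauerschmidt and Dagallier \cite{BD} to prove a log-Sobolev inequality.

Section \ref{sec:scatt} derives completeness from a hypothesis (P) on polynomials in the field. Section \ref{sec:model} proves (P) for $\phi^4_3$. The proofs of four localization lemmas are deferred to Appendix \ref{sec:app}.

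\section{Scattering in Massive Wightman Theories}\label{sec:scatt}

\subsection{Assumptions and Notations}

Let $\phi$ be a hermitian scalar Wightman field on $\R^{1+2}$ with energy $H$ and momentum $(P^1,P^2)$. We assume that $M\geq m>0$ on $\Omega^\perp$. Put $\H_E=\operatorname{Ran}\chi(H\leq E)$ and $\tau_t(A)=e^{itH}Ae^{-itH}$. The boost generators obey
\begin{equation}\label{eq:boost}
\tau_t(K^\nu)=K^\nu+tP^\nu,\qquad e^{ix\cdot P}K^\nu e^{-ix\cdot P}=K^\nu+x^\nu H .
\end{equation}
Wick products are taken with respect to the true vacuum. They are defined recursively by
\begin{equation}\label{eq:wick}
\phi(z_1)\cdots\phi(z_n)=\sum_{I\subset\{1,\dots,n\}}\Big\langle\Omega,\prod_{j\notin I}\phi(z_j)\Omega\Big\rangle\ \wick{\prod_{j\in I}\phi(z_j)},
\end{equation}
with all factors in their original order.

A {\em family} is a finite list of test functions $h_i\in\mathcal S(\R^{3n_i})$, $n_i\geq0$, with bounded total energy transfer. A {\em word} is a tuple $X=(i;x_1,\dots,x_{n_i})$ with spatial points $x_j\in\Z^2$. We set
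\[
\phi_X=\int h_i(z_1-x_1,\dots,z_{n_i}-x_{n_i})\,\wick{\phi(z_1)\cdots\phi(z_{n_i})}\,dz,\qquad
\Phi c=\sum_Xc(X)\phi_X\Omega .
\]
The map $\Phi$ is bounded on $\ell^2$ (Appendix \ref{sec:app}), and we also call it a family. If $u$ is smooth, then $u(H,P)\Phi$ is again a family. Our hypothesis is:
\begin{itemize}
\item[(P)] For every $E$ there is a family with $\|\Phi^*\psi\|\geq\|\psi\|$ for all $\psi\in\H_E$.
\end{itemize}

Let $U=U^1\times U^2$ be an open rectangle, possibly unbounded. A {\em Haag--Ruelle sequence in $U$} for a vector $\xi$ is an expression
\[
A_t=\sum_Xc_t(X)\,\tau_t(\phi_X)\qquad\text{with}\quad A_t\Omega\to\xi\quad(t\to\infty).
\]
Here $c_t$ is bounded in $\ell^2$ and is supported on words whose points $x_j/t$ lie in a fixed compact subset of $U$. The usual Haag--Ruelle operators of an isolated mass shell have this form up to $O(t^{-\infty})$, by stationary phase and the sampling theorem. A {\em grid} is a finite set of lines parallel to the axes.

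\begin{theorem}\label{thm:abstract}
Assume (P). For every $U$, a dense set of vectors in $\chi(P/H\in U)\h$ have Haag--Ruelle sequences in $U$. There is a unique unitary $W_+:\F(\h)\to\H$ such that
\[
W_+\,a^*(\xi_1)\cdots a^*(\xi_n)\Omega=\lim_{t\to\infty}A_{1,t}\cdots A_{n,t}\Omega
\]
whenever the $A_{j,t}$ are Haag--Ruelle sequences for $\xi_j\in\h$ in distinct cells of a grid. It intertwines the space-time translations.
\end{theorem}

The same theorem for the time-reflected field gives $W_-$.

We assume (P) for the rest of this section. The operators below map each $\H_E$ into a space of bounded energy. Error terms $O(\cdot)$ and form inequalities refer to an arbitrary fixed $\H_E$, or to $\ell^2$ for maps defined there. Constants and exponents $\eta>0$ may depend on $E$ and on the families involved, and may change from line to line. Where only one direction $\nu\in\{1,2\}$ matters, we write $x,P,K$ for $x^\nu,P^\nu,K^\nu$.

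\subsection{Localization}

Let $d(X,Y)$ be the Hausdorff distance between the sets of points of two words. A matrix is {\em local} if its entries are $O(\langle d(X,Y)\rangle^{-\infty})$. The number of words in a ball grows polynomially with the radius, so local matrices are bounded, by Schur's test, and their products are local.

Fix a smooth, locally finite partition $\sum_{k\geq0}g_k^2=1$ of $[0,\infty)$, with supports of length at most $1$, such that $\supp g_0\subset(-m,m)$ and $g_0(0)=1$.

\begin{lemma}\label{lem:frame}
There are families $\Phi_k$, each containing a factor $g_k(H)$, and self-adjoint local matrices $\kappa_k$ with $\Phi_k\kappa_k\Phi_k^*=g_k(H)^2$. Thus
\[
1=\sum_k\Phi_k\Psi_k,\qquad\Psi_k=\kappa_k\Phi_k^* .
\]
For any family $\Phi$, the entries of $\Psi_ke^{itH}\Phi$ are $O(d^{-\infty})$ in the region $d\geq C\langle t\rangle$, uniformly in $t$.
\end{lemma}

The next lemma replaces the energy-momentum tensor. Let $a=(a_0,a_1)$ be a real Lipschitz function of $x^\nu$. On the vector $\phi_X\Omega$, both $H$ and $P$ act as sums of derivatives, one for each argument of $h_i$. Let $\Phi^a$ be obtained by applying these derivatives with weights $a_0(x_j)$ and $a_1(x_j)$, respectively, for the $j$-th argument. If $a$ is unbounded, we work on {\em localized} vectors, that is, on vectors $\Phi c$ with rapidly decreasing $c$.

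\begin{lemma}\label{lem:gen}
There are symmetric operators $\PP[a]$, linear in $a$, which annihilate $\Omega$, change the energy by at most $1$, and equal $a_0H+a_1P$ for constant $a$. For every family,
\[
\PP[a]\Phi=\Phi^a+O(\Lip a).
\]
The commutators of $\PP[a]$ with $H,P^1,P^2$ are $O(\Lip a)$, and $K=\PP[(x,0)]+O(1)$.
\end{lemma}

For $T\geq1$ we define the averaged momentum flux and the {\em internal pressure} by
\[
V_T=T^{-1}(\tau_T-1)\PP[(0,x)],\qquad\Theta_T=V_T-P^2/H,
\]
where $P^2/H=(P^\nu)^2/H$ is set to zero on $\Omega$. The operator $V_T$ is the time average of $i[H,\PP[(0,x)]]$ over $[0,T]$. It is $O(1)$, and it commutes with energy and momentum up to $O(1/T)$.

Now divide $\Z^2$ into cells $I$, either two half planes or congruent squares. Let $\hat\H=\bigotimes_I\H$, with reference vector $\Omega$. We write $A_I$ for $A$ acting on the factor $I$, and $\hat A=\sum_IA_I$. The map $\hat\Phi:\ell^2\to\hat\H$ is defined like $\Phi$, except that the $j$-th field acts on the factor $I\ni x_j$ and Wick products are formed in each factor separately. A cell is {\em occupied} if its factor is orthogonal to $\Omega$. For the vector of a word, these are the cells that contain its points. The {\em cutting map} is
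\[
J=\sum_k\hat\Phi_k\Psi_k .
\]
Let $1_\rho$ project onto the words with no point within distance $\rho\geq1$ of a cell boundary.

\begin{lemma}\label{lem:cut}
Uniformly in the division, $\hat\Phi$ and $J$ are $O(1)$. For every family there is $\delta>0$ such that, for $|t|\leq\delta\rho$,
\begin{itemize}
\item[i)] $(Je^{itH}\Phi-e^{it\hat H}\hat\Phi)1_\rho$ and $(J^*\hat\Phi-\Phi)1_\rho$ are $O(\rho^{-\infty})$;
\item[ii)] $(JA\Phi-\hat A\hat\Phi)1_\rho=O(\Lip a+\|a\|_\infty\rho^{-\infty})$ for $A=\tau_t(\PP[a])$;
\item[iii)] $\big([A,e^{-itH}]\Phi-J^*[\hat A,e^{-it\hat H}]\hat\Phi\big)1_\rho=O(\Lip a)$ for $A=\PP[a]$.
\end{itemize}
\end{lemma}

To remove $1_\rho$ we average. Given $T$, put $L=T^4$ and take squares of side $R=\lceil T^2\rceil$. Let $\J$ be the direct sum of the maps $R^{-1}J$ over all $R^2$ translates of this division. Let $Ly_I$ be the $\nu$-th coordinate of a corner of $I$. For $\alpha=(\alpha_0,\alpha_1)$ bounded with two bounded derivatives, put
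\[
Y_\alpha=\PP[\alpha(\cdot/L)],\qquad\mathsf y_\alpha=\sum_I\alpha_0(y_I)H_I+\alpha_1(y_I)P_I .
\]
We say that $A$ has the {\em symbol} $\mathsf a$ if $A=\J^*\mathsf a\J+O(T^{-1/2})$. We abbreviate $(V_T)_I$ and $(\Theta_T)_I$ by $V_I$ and $\Theta_I$.

\begin{lemma}\label{lem:symb}
The following hold up to $O(T^{-1/2})$.
\begin{itemize}
\item[i)] $\J^*\J=1$, $\ \J Y_\alpha=\mathsf y_\alpha\J$, and $\J$ intertwines smooth functions of energy and momentum.
\item[ii)] $V_T$ has the symbol $\sum_IV_I$, and $\frac LT(\tau_T-1)Y_\alpha$ has the symbol $\sum_I\alpha_0'(y_I)P_I+\alpha_1'(y_I)V_I$.
\item[iii)] For a tuple $Y$ of operators $Y_\alpha$ and $F\in C_0^\infty$ let $F(Y)=\int\hat F(s)e^{is\cdot Y}ds$. Then $\J F(Y)=F(\mathsf y)\J$. If the symmetric operators $\dot Y$ have symbols linear in $H_I,P_I,V_I$ with bounded coefficients, then
\[
\tfrac LT\big(F(Y+\tfrac TL\dot Y)-F(Y)\big)=\nabla F(Y)\cdot\dot Y .
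\]
The errors here carry the factor $\int|\hat F(s)|\langle s\rangle^2ds$.
\end{itemize}
\end{lemma}

{\em Remark.} Before taking a function of an operator we multiply it on both sides by $g(H)$, where $g\in C_0^\infty$ equals $1$ near the energy range under consideration. This makes it bounded and self-adjoint. The factor $g$ drops out within the stated errors, and we do not display it. By i) and iii), symbols multiply in products with at most one factor of type ii). All the symbols above commute up to $O(1/T)$.

\subsection{The Internal Pressure}

\begin{proposition}\label{prop:pos}
For every $E$ there is $\eta>0$ such that $\Theta_T\geq-CT^{-\eta}$ on $\H_E$.
\end{proposition}

\begin{proof}
The claim is trivial for $E<m$. We assume it for $E-m/2$. The symbol of $\Theta_T$ is
\begin{equation}\label{eq:theta}
\vartheta=\sum_IV_I-\hat P^2/\hat H=\sum_I\Theta_I+\sum_IH_I\big(P_I/H_I-\hat P/\hat H\big)^2 .
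\end{equation}
By Lemma \ref{lem:symb} i), symbols need only be considered on $\hat H\leq E+m/2$. If two or more cells are occupied, each has energy at most $E-m/2$. On this subspace, $\vartheta\geq-CT^{-\eta}$.

For the remaining states we use a virial. Put
\[
A=\sum_{I,I'}P_IH_{I'}\sin(y_I-y_{I'}),\qquad N=\sum_{I,I'}H_IH_{I'}\big(1-\cos(y_I-y_{I'})\big).
\]
These are polynomials in five symbols $\mathsf y_\alpha$, with $\alpha=(1,0)$, $(\cos,0)$, $(\sin,0)$, $(0,\cos)$, $(0,\sin)$. Let a dot denote the derivative computed from Lemma \ref{lem:symb} ii) and the chain rule. Up to $O(1/T)$,
\[
\dot N=2A,\qquad\dot A=\sum_{I,I'}(V_IH_{I'}-P_IP_{I'})\cos(y_I-y_{I'}).
\]
Choose $\chi\in C_0^\infty(-1,1)$, equal to $1$ near $0$ and nonincreasing on $[0,1]$, with $\sqrt{1-\chi}$ smooth. Let $\delta=T^{-1/12}$ and $b=A\chi(N/\delta)$. As a function of five variables, cut off outside a fixed ball, $b$ obeys $\int|\hat b|\langle s\rangle^2\leq C\delta^{-5}$. The errors of the calculus are thus $O(\delta^{-5}T^{-1/2})=O(\delta)$.

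An occupied cell has $H_I\geq m$. Where $\chi(N/\delta)\neq0$, we therefore have $1-\cos(y_I-y_{I'})\leq\delta/m^2$ for all occupied $I,I'$. Hence $b=O(\sqrt\delta)$, and
\[
\dot b=\chi\dot A+2\delta^{-1}A^2\chi'\leq\operatorname{Re}\,\chi\hat H\vartheta+O(\delta).
\]
The factor $1-\chi$ vanishes unless at least two cells are occupied. Distributing its square root, and that of $\hat H$, to both sides of $\vartheta$, we get
\[
\operatorname{Re}\hat H\vartheta-\dot b\geq\operatorname{Re}(1-\chi)\hat H\vartheta-O(\delta)\geq-CT^{-\eta}.
\]
For $B=b(Y)$ this means that $B=O(\sqrt\delta)$ and, on $\H_E$,
\[
\operatorname{Re}H\Theta_T\geq\tfrac LT(\tau_T-1)B-CT^{-\eta}.
\]
Apply $\tau_t$ and average over $0\leq t\leq L$. The first term on the right becomes $O(\sqrt\delta)$. The left side becomes $H^{1/2}\Theta_LH^{1/2}+O(T/L)$. Since $L=T^4$ is arbitrary and $H\geq m$ on $\Omega^\perp$, the claim follows.
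\end{proof}

The next result is our form of Mourre's estimate. Let $\Theta^{\rm tot}_T$ be the sum of the pressures in the two directions.

\begin{proposition}\label{prop:mourre}
If $\psi\in\H_E\cap\Omega^\perp$ and $\sprod\psi{\Theta^{\rm tot}_T\psi}\to0$ as $T\to\infty$, then $\psi\in\h$.
\end{proposition}

\begin{proof}
Call a sequence of unit vectors $\psi_n\in\H_E\cap\Omega^\perp$ {\em pressureless} if $\sprod{\psi_n}{\Theta^{\rm tot}_{T_n}\psi_n}\to0$ for some $T_n\to\infty$. Let $Z_E$ be the set of $\mu$ such that $(M-\mu)\psi_n\to0$ for some pressureless sequence.

By Proposition \ref{prop:pos}, being pressureless is equivalent to $\chi(H\leq E)\Theta^{\rm tot}_{T_n}\psi_n\to0$. This property survives multiplication by a smooth function of $M$. Localizing $M$ and passing to a diagonal sequence, we see that {\em every limit of the mass distributions of a pressureless sequence is supported in $Z_E$}. The same argument applies to mixed states. It is therefore enough to prove that $Z_E$ is countable. We show that any $\mu\in Z_E$ which is not an eigenvalue of $M$ is a finite sum of elements of $Z_{E-m/2}$. Induction on $E$ then finishes the proof.

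First we claim that, for every family and every $r$,
\begin{equation}\label{eq:compact}
\|1_{\operatorname{diam}X\leq r}\,\Phi^*\chi(|M-\mu|\leq\delta)\|\to0\qquad(\delta\to0).
\end{equation}
The words in question form finitely many orbits under $\Z^2$. For the orbit of a nonempty word $X$, the square of the norm is at most $\sum_x|\sprod\xi{e^{-ix\cdot P}\xi}|$, where $\xi=\chi(|M-\mu|\leq\delta)\phi_X\Omega\to0$. The operator $H^{-1/2}K^\nu H^{-1/2}$ commutes with $M$, and by (\ref{eq:boost}) its commutator with $e^{-ix\cdot P}$ is $x^\nu e^{-ix\cdot P}$. Commuting three times bounds the summand by $C\langle x\rangle^{-3}$, uniformly in $\delta$. This proves (\ref{eq:compact}).

Let $\psi_n$ be a pressureless sequence for $\mu$, and fix $T$. Up to $O(T/T_n)$, the operator $\Theta^{\rm tot}_{T_n}$ is a time average of $\Theta^{\rm tot}_T$. So suitable time translates $\psi_n'$ of $\psi_n$ obey $\limsup_n\sprod{\psi_n'}{\Theta^{\rm tot}_T\psi_n'}\leq0$. By (\ref{eq:compact}) and the locality of $\kappa_k$, the part of $\J\psi_n'$ with only one occupied cell tends to zero. Letting $T$ grow slowly, we obtain a pressureless sequence for $\mu$ in which, asymptotically, at least two cells are occupied.

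Number the occupied cells lexicographically, and pass to a subsequence along which the joint distribution of their number, energies and momenta converges. Each term on the right of (\ref{eq:theta}) is asymptotically nonnegative, for either direction. So each has expectation tending to zero. In the limit, therefore, all cells have masses in $Z_{E-m/2}$ and a common velocity. Their total mass, which is $\mu$, is then the sum of their masses.
\end{proof}

\subsection{A Propagation Estimate}

From now on $L=t$ and $T=t^{1/4}$. For a time dependent observable we use the discrete Heisenberg derivative
\[
DY_t=\tfrac tT\big(\tau_T(Y_{t+T})-Y_t\big).
\]
Let $t_1=1$, $t_{n+1}=t_n+t_n^{1/4}$ and $\theta_n=t_n^{-3/4}$. The increment of $\tau_t(Y_t)$ from $t_n$ to $t_{n+1}$ is $\theta_n\tau_{t_n}(DY_{t_n})$. Sums with weights $\theta_n$ behave like integrals with respect to $dt/t$. For real $f$ put
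\[
\E_f=Y_{(f,0)},\qquad Q_f=Y_{(f-yf',\,f')},\qquad\Lambda_f=Q_f-\E_f .
\]
In $Q_f$ we require $f''\in C_0^\infty$, and in $\E_f$ and $\Lambda_f$ we require $f\in C_0^\infty$.

\begin{theorem}\label{thm:prop}
Let $S_t=DQ_f$ with $f$ convex, or let $S_t=\Lambda_f^2$. Then $S_t\geq-Ct^{-\eta}$ on $\H_E$, and
\[
\sum_n\theta_n\,|\sprod\psi{\tau_{t_n}(S_{t_n})\psi}|\leq C\|\psi\|^2,\qquad\psi\in\H_E .
\]
\end{theorem}

\begin{proof}
If $\alpha'$ has compact support, then $\alpha(x/(t+T))=\alpha(y)-\frac Tty\alpha'(y)+O(T^2/t^2)$ with $y=x/t$. By Lemma \ref{lem:symb}, $DY_\alpha$ has the symbol
\[
\sum_I\alpha_0'(y_I)(P_I-y_IH_I)+\alpha_1'(y_I)(V_I-y_IP_I).
\]
In particular,
\begin{equation}\label{eq:DE}
D\E_f=\Lambda_f+O(t^{-\eta}),
\end{equation}
both sides having the symbol $\sum_If'(y_I)(P_I-y_IH_I)$. The symbol of $DQ_f$ is
\[
\sum_If''(y_I)\big(\Theta_I+(P_I-y_IH_I)^2/H_I\big).
\]
For convex $f$, Proposition \ref{prop:pos} gives $DQ_f\geq-Ct^{-\eta}$. The sum of the increments of $\tau_t(Q_f)$ is bounded, and $\sum\theta_nt_n^{-\eta}<\infty$. This proves the first case. If $f_0$ is convex with $f_0''\geq1$ on $\supp f$, then the Schwarz inequality for the symbols gives $\Lambda_f^2\leq C\,DQ_{f_0}+Ct^{-\eta}$. This proves the second.
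\end{proof}

\begin{corollary}\label{cor:asy}
The limits $\E_f^+=\lim_{t\to\infty}\tau_t(\E_f)$ exist strongly on every $\H_E$. They commute with each other, for both directions, and with the translations. In a joint spectral representation,
\[
\E_f^+=\int f\,d\e^\nu,
\]
where $\e^1$ and $\e^2$ are positive measures of finite support and total mass $H$. Let $\h_0$ be the subspace on which both are nonzero point masses. Then $\h_0\subset\h$, and on $\h_0$ the measure $\e^\nu$ sits at $P^\nu/H$.
\end{corollary}

\begin{proof}
For convex $f$ the compression of $\tau_{t_n}(Q_f)$ to $\H_{E+1}$ is bounded, and it increases up to summable errors. So it converges strongly. Every $f\in C_0^\infty$ is a difference of two such convex functions. By (\ref{eq:DE}),
\[
\tau_{t_{n+1}}(\E_f)=(1-\theta_n)\tau_{t_n}(\E_f)+\theta_n\tau_{t_n}(Q_f)+O(\theta_nt_n^{-\eta}).
\]
Since $\sum\theta_n=\infty$, the operators $\tau_t(\E_f)$ and $\tau_t(Q_f)$ have the same limit. Between $t_n$ and $t_{n+1}$ they vary only by $O(\theta_n)$.

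The symbols show that the limits commute and that $0\leq\E_f^+\leq\|f\|_\infty H$ for $f\geq0$. They also show that $\E^+_{f_1}\cdots\E^+_{f_n}=0$ on $\H_E$ if the supports are disjoint and $nm>E$. This gives the measures and the finiteness of their supports.

Let $\psi\in\H_E$ be localized. By Lemma \ref{lem:frame} there is $v_0=v_0(E)$ such that
\begin{equation}\label{eq:large}
\Psi_ke^{-itH}\psi\ \text{ decreases rapidly on words with a point }|x_j|\geq v_0t .
\end{equation}
So only the values of $\alpha$ on $[-v_0,v_0]$ matter in $\lim\tau_t(Y_\alpha)\psi$. Taking $f=1$, $y$ and $y^2/2$ there, and using $\E_f$, $Q_f$ and $Q_f+\E_f$ respectively, we find
\[
\int d\e^\nu=H,\qquad\int v\,d\e^\nu=P^\nu,\qquad\int v^2d\e^\nu=\operatorname*{w-lim}_{T\to\infty}V_T .
\]
These identities extend to all vectors of bounded energy by density. On $\h_0$ they give $\Theta_T^{\rm tot}\to0$ weakly, and Proposition \ref{prop:mourre} applies.
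\end{proof}

\subsection{Existence and Completeness of Scattering States}

Let $\H^+(U)$ be the spectral subspace on which $\supp\e^\nu\subset U^\nu$ for $\nu=1,2$.

\begin{lemma}\label{lem:supp}
i) Let $F\in C_0^\infty(-m,m)$, and let $f\geq0$ equal $1$ near a compact set $\Delta$. Then the part of $\Psi_kF(\E_f)$ on words with a point $x_j^\nu\in t\Delta$ is $O(t^{-\eta})$.

ii) The vectors having a Haag--Ruelle sequence in $U$ form a dense subspace of $\H^+(U)$.
\end{lemma}

\begin{proof}
i) Let $1'$ project onto the words with a point $x_j^\nu/t$ in a small neighborhood of $\Delta$. For large $t$ such a word occupies a cell with $f(y_I)=1$. Hence $\mathsf y_{(f,0)}\geq m$ on the range of $\hat\Phi_k1'$. Averaging Lemma \ref{lem:cut} i) as in Lemma \ref{lem:symb}, we get $F(\E_f)\Phi_k1'=O(t^{-\eta})$. Now take adjoints and use the locality of $\kappa_k$.

ii) The limit of a Haag--Ruelle sequence in $U$ lies in $\H^+(U)$ by Lemma \ref{lem:gen}. Conversely, let $\psi\in\H_E$ have both measures supported in fixed compact subintervals of the $U^\nu$. Such vectors are dense. If $\E_f^+\psi=0$ and $F(0)=1$, then $\psi=\lim\tau_t(F(\E_f))\psi$. By i) and (\ref{eq:large}), we may discard from $\psi=e^{itH}\sum_k\Phi_k\Psi_ke^{-itH}\psi$ all words that leave a slightly larger compact rectangle, with an error $o(1)$.
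\end{proof}

We come to the step at which separation in velocity is turned into convergence.

\begin{proposition}\label{prop:split}
Let the line $v^\nu=c$ divide $U$ into $U_-$ and $U_+$. If $A_t^\pm$ are Haag--Ruelle sequences in $U_\pm$ for $\xi_\pm$, then
\[
\xi_-\times\xi_+=\lim_{t\to\infty}A_t^-A_t^+\Omega
\]
exists and has a Haag--Ruelle sequence in $U$. The product $\times$ extends to an isometry of $\H^+(U_-)\otimes\H^+(U_+)$ into $\H^+(U)$ which intertwines the translations. Its range contains the subspace on which $\e^\nu(\{c\})=0$.
\end{proposition}

\begin{proof}
Let $J_t:\H\to\H\otimes\H$ be the cutting map for the line $x^\nu=ct$, and put $\tilde J_t=e^{it\hat H}J_te^{-itH}$. Choose $0\leq f\in C_0^\infty$ equal to $1$ near $c$, a function $F\in C_0^\infty(-m,m)$ equal to $1$ near $0$, and $g\in C_0^\infty$. Define
\[
G_t=\big(F(\E_f)+F'(\E_f)\Lambda_f\big)g(H),\qquad W_t=\tilde J_t\,\tau_t(G_t).
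\]

{\em Step 1: $W_t$ and $W_t^*$ converge strongly.} Call an operator {\em clear} if it has the form $\sum_k\Phi_k1_\rho\,O(1)+O(t^{-\eta})$, where $1_\rho$ refers to the line $x^\nu=ct$ and $\rho$ is a fixed multiple of $t$. By Lemma \ref{lem:supp} i), every $F^{(j)}(\E_f)g(H)$ is clear, and so is $G_t$. Moving the line slightly does not change $\hat\Phi_k1_\rho$. So Lemma \ref{lem:cut} i) gives, for clear $B$ and some $\delta>0$,
\begin{equation}\label{eq:clear}
(\tilde J_s-\tilde J_t)\tau_t(B)=O(t^{-\eta})\qquad\text{if }|s-t|\leq\delta t .
\end{equation}
Write $f=f_+-f_-$ with $f_\pm$ convex. In $DG_t$ the terms linear in $\Lambda_f$ cancel, by (\ref{eq:DE}) and the chain rule. What remains is
\begin{equation}\label{eq:DG}
DG_t=\big(F''(\E_f)\Lambda_f^2+F'(\E_f)DQ_{f_+}-F'(\E_f)DQ_{f_-}\big)g(H)+O(t^{-\eta}).
\end{equation}
This is clear as well. For $t_p\leq t_q\leq(1+\delta)t_p$ we use (\ref{eq:clear}) to replace $\tilde J_{t_q}$ by $\tilde J_{t_p}$, sum the increments of $\tau_t(G_t)$, and use (\ref{eq:clear}) again in each term. The result is
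\[
W_{t_q}-W_{t_p}=\sum_{p\leq n<q}\theta_n\,e^{it_n\hat H}J_{t_n}DG_{t_n}e^{-it_nH}+O(t_p^{-\eta}).
\]
The errors are summable over geometrically growing blocks.

Each term of $J_tDG_t$ has the form $\pm BS+O(t^{-\eta})$, where $B=J_tF^{(j)}(\E_f)g(H)$ and $S$ is one of the operators of Theorem \ref{thm:prop}. Put $S'=\hat S$ if $S=DQ_{f_\pm}$, and $S'=(\hat\Lambda_f)^2$ if $S=\Lambda_f^2$. Then $S'$ obeys Theorem \ref{thm:prop} on $\H\otimes\H$. The operator $S$ commutes with the clear factor up to $O(t^{-\eta})$, so Lemma \ref{lem:cut} ii) gives $BS=S'B+O(t^{-\eta})$. Approximating $|s|^{1/2}$ by smooth functions, we obtain $B|S|^{1/2}=|S'|^{1/2}B+O(t^{-\eta})$ with a smaller $\eta$. Since $S=|S|+O(t^{-\eta})$,
\[
BS=|S'|^{1/2}B|S|^{1/2}+O(t^{-\eta}).
\]
Insert this in a matrix element of $W_{t_q}-W_{t_p}$ and apply the Schwarz inequality to the sum over $n$. By Theorem \ref{thm:prop}, either factor is bounded uniformly over unit vectors, and tends to zero as $p\to\infty$ for a fixed vector. This proves Step 1.

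{\em Step 2: the product.} By (\ref{eq:wick}), $\phi_X\phi_Y$ differs from the Wick product of all its fields by terms in which a truncated function connects $X$ with $Y$. For the words of $A_t^-$ and $A_t^+$ these terms are $O(t^{-\infty})$, and there are only polynomially many words. Hence, up to $O(t^{-\infty})$,
\[
A_t^-A_t^+\Omega=e^{itH}\Phi c_t,\qquad A_t^-\Omega\otimes A_t^+\Omega=e^{it\hat H}\hat\Phi c_t,
\]
where $\Phi$ is the product family and the words of $c_t$ avoid a strip around the line. Choose $f$ supported inside the strip, and $g=1$ on the energy range of $\Phi$. Then $\E_f\Phi c_t\to0$, and so $G_t^*\Phi c_t=\Phi c_t+o(1)$. By Lemma \ref{lem:cut} i),
\[
A_t^-A_t^+\Omega=W_t^*(\xi_-\otimes\xi_+)+o(1),
\]
which converges. The same lemma shows that inner products factorize. Thus $\times$ is well defined and isometric. Translating the test functions shows that it intertwines the translations.

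{\em Step 3: the range.} It suffices to treat $\psi$ as in the proof of Lemma \ref{lem:supp} ii), with $\e^\nu$ vanishing on a fixed neighborhood of $c$. That proof gives $\psi=e^{itH}\Phi c_t+o(1)$, with words that also avoid a strip around the line. For suitable $f$ and $g$ we have $\tau_t(G_t)\psi\to\psi$. By Step 1,
\[
\hat\psi=\lim\tilde J_t\psi=\lim e^{it\hat H}\hat\Phi c_t
\]
exists, and $\|\hat\psi\|=\|\psi\|$. Lemma \ref{lem:gen}, applied in each factor, shows that $\hat\psi\in\H^+(U_-)\otimes\H^+(U_+)$. By Lemma \ref{lem:cut} i), $\sprod\psi{\xi_-\times\xi_+}=\sprod{\hat\psi}{\xi_-\otimes\xi_+}$. So the adjoint of the isometry $\times$ preserves the norm of $\psi$, and $\psi$ lies in its range.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abstract}]
Put $\h_0(U)=\h_0\cap\H^+(U)=\chi(P/H\in U)\h_0$. The proof of Lemma \ref{lem:supp} ii) provides Haag--Ruelle sequences for a dense subset of $\h_0(U)$. Given a grid, apply Proposition \ref{prop:split} first within each column and then across the columns. The order of the factors is irrelevant by locality. This defines $W_+$ as an isometry on the subspace $\bigotimes_U(\mathbb C\Omega\oplus\h_0(U))$ of $\F(\h_0)$, where $U$ runs over the cells. The momentum is absolutely continuous on each mass shell. Hence these subspaces increase under refinement of the grid, and their union is dense. The definitions agree by multilinearity. We obtain an isometry $W_+:\F(\h_0)\to\H$ which intertwines the translations.

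We show by induction on $E$ that $\H^+(U)\cap\H_E\subset W_+\F(\h_0(U))$ for all $U$. This is clear for $\Omega$ and for vectors in $\h_0$. A vector orthogonal to these is a countable orthogonal sum of vectors $\psi$ for which, with some $\nu$ and some rational $c$, the measure $\e^\nu$ charges both sides of $c$ but not $c$ itself. Such a $\psi$ is the image under $\times$ of a vector $\hat\psi$ of energy at most $E$. Since $\psi$ is orthogonal to $\H^+(U_\pm)$, we have $\hat\psi\in\Omega^\perp\otimes\Omega^\perp$. Both factors therefore have energy at most $E-m$, and the induction hypothesis applies to them.

Thus $W_+$ is onto. On the sectors of $\F(\h_0)$ with two or more particles the mass is absolutely continuous. Hence $\h=\h_0$.
\end{proof}

\section{The $\phi^4_3$ Model}\label{sec:model}

\subsection{Properties of the Model}

In this section constants are independent of $\eps$ and $\ell$. Gradients refer to the inner product of $L^2(\T)$, and $\|A\|^2=\Ex|A|^2$ for scalar or $L^2(\T)$-valued $A$. The first coordinate $t$ of $z\in\T$ is the Euclidean time, and $|z|$ is the maximum norm on the torus.

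Let $G_u$ be the two-point function of (\ref{eq:model}) with $\sigma$ replaced by $\sigma+u$, and let $\chi_u=\int G_u$. A {\em tilt} is a measure obtained from (\ref{eq:model}) by fixing the field on some set of sites and multiplying the density by $\exp\int(h\ph-\frac12b\ph^2)$, with arbitrary functions $h$ and $b\geq0$. We use the following known results.
\begin{itemize}
\item[(K1)] The inequalities of Griffiths and Lebowitz hold, and the moments are bounded by the Gaussian moments with covariance $G_0$. The measure is reflection positive in planes through sites and between sites. The infrared bound, (H1) and the monotonicity of $G_0$ give $G_0(z)\leq C/(|z|+\eps)$. See \cite{FFS,BFS}.
\item[(K2)] For every tilt with $b\geq u$,
\[
0\leq\Cov(\ph(z),\ph(z'))\leq G_u(z-z').
\]
This is the Ding--Song--Sun inequality \cite{DSS}, in the form of \cite[Proposition 2.4]{BD}, followed by Griffiths' inequality.
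\item[(K3)] $\chi_u\leq(1+u)^{-1}+r(u)$ for a fixed integrable function $r\geq0$ on $[0,\infty)$. For large $u$ this is \cite[Proposition 4.1]{BD}, whose parameter is $1/u$. For bounded $u$ it follows from (H1).
\end{itemize}
As $\chi_u$ decreases in $u$, (K3) implies $\chi_u\leq C/(1+u)$.

\begin{lemma}\label{lem:mom}
There is $\gamma>0$ such that $\int(e^{\gamma|z|}-1)^2G_u(z)\,dz\leq C(1+u)^{-2}$.
\end{lemma}

\begin{proof}
Let $\delta_u=\int(\cosh2\gamma t-1)G_u$. By lattice symmetry it suffices to bound $\delta_u$. The Lebowitz inequality gives $-\partial_uG_u\leq G_u*G_u$, and hence $-\delta_u'\leq2\chi_u\delta_u+\delta_u^2$. Put $\omega(u)=(1+u)^2\exp(2\int_0^ur)$. Then $(1/\omega\delta_u)'\leq1/\omega$, and $\int_0^\infty1/\omega\leq1$. On a fixed lattice only nearest neighbors contribute as $u\to\infty$, and $u^2\delta_u\to2\eps^{-2}(\cosh2\gamma\eps-1)\leq C\gamma^2$. So $1/\omega\delta_u\geq(C\gamma^2)^{-1}-1\geq1$ if $\gamma$ is small.
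\end{proof}

\subsection{Observing the Field with Noise}

Let $\ph$ be distributed according to a tilt. Put $y_u=u\ph+\beta_u$, where $\beta$ is an independent standard Brownian motion in $L^2(\T)$. Given $y$ up to time $u$, the law of $\ph$ is tilted further by $\exp\int(y_u\ph-\frac u2\ph^2)$. Its covariance $\Sigma_u$ therefore obeys (K2).

For a function $A$ of the field let $A_u=\Ex[A|y_u]$. Its gradient with respect to $y_u$ is $a_u=\Cov(A,\ph\,|\,y_u)$. The equations of stochastic localization \cite{El}, which follow from It\^o's formula, are
\begin{equation}\label{eq:ito}
dA_u=\sprod{a_u}{d\tilde\beta_u},\qquad da_u=(\nabla a_u)\,d\tilde\beta_u-\Sigma_ua_u\,du,
\end{equation}
where $\tilde\beta$ is a Brownian motion. With the same notation for a second function $B$, they give
\begin{equation}\label{eq:cov}
\Ex AB-\Ex A_sB_s=\int_s^\infty\Ex\sprod{a_u}{b_u}\,du .
\end{equation}
The Schwarz inequality gives $\|a_u\|^2\leq\chi_u\|A\|^2$.

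\begin{lemma}\label{lem:grad}
Let $A$ and $B$ depend only on the field in sets $\Gamma$ and $\Gamma'$ at distance $D$. For every tilt,
\begin{itemize}
\item[i)] $|\Cov(A,B)|\leq Ce^{-\gamma D}\|\nabla A\|\,\|\nabla B\|$;
\item[ii)] $\|\dist(\cdot,\Gamma)^2a_u\|\leq C(1+u)^{-5/4}\|A\|$;
\item[iii)] $|\Ex AB-\Ex A_sB_s|\leq CD^{-2}(1+s)^{-3/4}\|A\|\,\|B\|$ for $s\geq0$.
\end{itemize}
\end{lemma}

{\em Remark.} For $A=B$, i) is a Poincar\'e inequality, a consequence of the method of \cite{BD}. It is essential for us that no derivative of $A$ occurs in ii) and iii).

\begin{proof}
By approximation we may assume that $A$ is smooth with bounded derivatives. Integration by parts gives $ua_u=\Ex[\nabla A|y_u]-\Cov(A,\nabla\mathcal S\,|\,y_u)$, where $e^{-\mathcal S}$ is the density of the tilt. So $ua_u\to\nabla A$ in $L^2$ as $u\to\infty$, on a fixed lattice.

For a weight $w\geq0$ put $n(u)=\|wa_u\|$. By (\ref{eq:ito}), $n'\geq-\|w\Sigma_ua_u\|$. Suppose that
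\[
\|w\Sigma_ua_u\|\leq\big((1+u)^{-1}+r_1(u)\big)n(u)+e(u)
\]
with $r_1\geq0$ integrable. Gronwall's lemma then yields
\begin{equation}\label{eq:gronwall}
(1+u)\,n(u)\leq C\|w\nabla A\|+C\int_u^\infty(1+v)e(v)\,dv .
\end{equation}

i) Take $w=e^{\pm\gamma\dist(\cdot,\Gamma)}$. By (K2), Lemma \ref{lem:mom} and the Schwarz inequality, the operator $w\Sigma_uw^{-1}$ has norm at most $\int e^{\gamma|z|}G_u\leq\chi_u+C(1+u)^{-3/2}$. So (\ref{eq:gronwall}) holds with $e=0$. Use the two signs for $A$ and $B$ in (\ref{eq:cov}), with $s=0$.

ii) Take $w=\dist(\cdot,\Gamma)^2$ and $\theta=(1+u)^{-1/4}$. Then $w(z)\leq(1+\theta)w(z')+2\theta^{-1}|z-z'|^2$. By (K2) and Lemma \ref{lem:mom},
\[
\|w\Sigma_ua_u\|\leq(1+\theta)\chi_un(u)+C\theta^{-1}(1+u)^{-2}\|a_u\| .
\]
So (\ref{eq:gronwall}) holds with $e(u)=C(1+u)^{-9/4}\|A\|$, while $w\nabla A=0$.

iii) Every site is at distance at least $D/2$ from $\Gamma$ or from $\Gamma'$. Use ii) for one factor in (\ref{eq:cov}) and the bound by $\chi_u^{1/2}$ for the other.
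\end{proof}

\subsection{Approximation by Polynomials of Bounded Degree}

We return to the measure (\ref{eq:model}) and observe the field only on a set $S$. Let $Y_u$ be the restriction of $y_u$ to $S$, and let $\chi\geq\chi_0$ be the bound in (H1).

\begin{lemma}\label{lem:jackson}
Let $g\in L^2$ be a function of $Y_{2s}$ which is orthogonal to all polynomials in $Y_{2s}$ of degree at most $n$. Then
\[
\|\Ex[g|Y_s]\|^2\leq\frac{e^{3\chi s}}{n+1}\,\|g\|^2 .
\]
\end{lemma}

{\em Remark.} The number of variables does not enter. The proof is a frequency argument of the Agmon--Nirenberg type \cite{AN}. For log-concave measures, Klartag and Putterman \cite{KP} proved a monotonicity of the same quotient in the opposite direction.

\begin{proof}
By density we may take $g$ to be a polynomial, which justifies the integrations by parts below. For $0<u<2s$ put $g_u=\Ex[g|Y_u]$ and $v(u)=\|g_u\|^2$. Let $\Sigma$ be the covariance of $\ph|_S$ given $Y_u$. By (K2), $0\leq\Sigma\leq\chi$ as an operator. Equations (\ref{eq:ito}) hold for $g_u$ and give
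\[
v'=\Ex|\nabla g_u|^2,\qquad v''=\Ex|\nabla^2g_u|^2-2\,\Ex\sprod{\nabla g_u}{\Sigma\nabla g_u}.
\]
The law of $Y_u$ has a density $e^{-\mathcal U}$ with $\nabla^2\mathcal U=1/u-\Sigma$. For $\mathcal L=\Delta-\nabla\mathcal U\cdot\nabla$, Bochner's identity reads
\[
\|\mathcal Lg_u\|^2=\Ex|\nabla^2g_u|^2+\Ex\sprod{\nabla g_u}{(1/u-\Sigma)\nabla g_u}\leq v''+(1/u+\chi)v' .
\]
Since $v'=-\Ex g_u\mathcal Lg_u$, we get $v'^2\leq v\,(v''+(1/u+\chi)v')$. Thus $ue^{\chi u}v'/v$ is nondecreasing where $v>0$. We may assume $v(s)>0$. With $N=se^{\chi s}v'(s)/v(s)$, it follows that
\begin{equation}\label{eq:order}
v(u)\geq v(s)(u/s)^N\qquad\text{for }0<u\leq s .
\end{equation}

On the other hand, given $Y_{2s}$, the process $Y_u$ is a Brownian bridge. Hence
\[
g_u(y)=\frac{\Ex\,ge^{k}}{\Ex\,e^k},\qquad k=\frac{\sprod y{Y_{2s}}-\frac u{4s}|Y_{2s}|^2}{2s-u}.
\]
Expand $e^k$ in powers of $Y_{2s}$. The terms of degree at most $n$ drop out, so that $g_u(y)=O((|y|+\sqrt u)^{n+1})$ for small $y$ and $u$. Therefore $v(u)=O(u^{n+1})$ as $u\to0$. The constant may depend on the lattice, but comparison with (\ref{eq:order}) gives $N\geq n+1$ regardless.

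Finally, $v''\geq-2\chi v'$ and $\int_s^{2s}v'\leq\|g\|^2$ imply $sv'(s)\leq e^{2\chi s}\|g\|^2$. Together with $N\geq n+1$ this is the claim.
\end{proof}

Wick products of random variables are defined by (\ref{eq:wick}), with $\Ex$ in place of the vacuum.

\begin{proposition}\label{prop:lattice}
Let $S=\{-2<t<0\}$. For every $\delta>0$ there are $n$ and $C_\delta$ such that, if $A$ and $B$ depend only on the field at $t=-1$ and at $t=1$ respectively,
\[
|\Ex AB|\leq\delta\|A\|\,\|B\|+C_\delta\|A\|\sum_{k\leq n}\big\|\Ex[B\,\wick{\ph^{\otimes k}}]\big\|_{L^2(S^k)} .
\]
\end{proposition}

\begin{proof}
Let $s\geq1$. Given $Y_s$, the field is distributed according to a tilt. By Lemma \ref{lem:grad} i), the remaining components of $y_s=s\ph+\beta_s$ then satisfy a Poincar\'e inequality with constant $Cs^2$. So Lemma \ref{lem:grad} ii) gives
\[
\|A_s-\Ex[A|Y_s]\|\leq Cs\|1_{S^c}a_s\|\leq Cs^{-1/4}\|A\| .
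\]
Combining this with Lemma \ref{lem:grad} iii), we obtain
\[
|\Ex AB|\leq Cs^{-1/4}\|A\|\,\|B\|+\|A\|\,\|\Ex[B|Y_s]\| .
\]
Fix $s$ with $Cs^{-1/4}\leq\delta/2$. Write $\Ex[B|Y_{2s}]=p+g$, where $p$ is the orthogonal projection onto the polynomials of degree at most $n$. By Lemma \ref{lem:jackson}, $\|\Ex[B|Y_s]\|\leq\|p\|+\frac\delta2\|B\|$ if $n$ is large.

It remains to bound $\|p\|$. Write $p=\sum_{k\leq n}\sprod{c_k}{\wick{Y_{2s}^{\otimes k}}}$ with symmetric $c_k$. A derivative of a Wick monomial is a Wick monomial, and these have mean zero in positive degree. Repeated use of the Poincar\'e inequality therefore gives
\begin{equation}\label{eq:wickbound}
\|\sprod c{\wick{Y_{2s}^{\otimes k}}}\|+\|\sprod c{\wick{\ph^{\otimes k}}}\|\leq C_k\|c\|_{L^2(S^k)} .
\end{equation}
For fixed $\ph$, the top Hermite component of $p$ in the noise shows that $\|p\|^2\geq n!\,(2s)^n\|c_n\|^2$. Subtracting the top term, using (\ref{eq:wickbound}) and descending in the degree, we get $\|c_k\|\leq C\|p\|$ for all $k$. The noise is independent of $\ph$, so
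\[
\|p\|^2=\Ex Bp=\sum_k(2s)^k\sprod{c_k}{\Ex[B\,\wick{\ph^{\otimes k}}]}.
\]
This proves the proposition.
\end{proof}

\subsection{The Continuum Limit}

We regard lattice moments as step functions.

\begin{lemma}\label{lem:limit}
Along the sequence in (H2), the moments converge in $L^2_{\rm loc}$. The $L^2$ norm of a truncated moment over a product of unit cubes decays exponentially in the diameter of their union, uniformly in the lattice.
\end{lemma}

\begin{proof}
By (K1) the moments are bounded in $L^{5/2}$ on products of unit cubes, and pointwise away from coinciding points. For the first claim it therefore suffices to prove equicontinuity near configurations whose points differ pairwise in every coordinate. It is enough to move all points on one side of a coordinate plane by a small $h$, perpendicularly to the plane. Let $A$ and $B$ be the products of the fields on the two sides, $\theta$ the reflection, $B_h$ the translate, and $q(h)=\Ex[\theta B\cdot B_h]$. Reflection positivity shows that $q$ is convex near $0$ and that
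\[
|\Ex A(B_h-B)|^2\leq\Ex[\theta A\cdot A]\,\big(q(0)-2q(h)+q(2h)\big).
\]
A bounded convex function is locally Lipschitz, so the right side is $O(h)$.

For the second claim, split the cubes into two groups at a distance comparable to the diameter. The covariance of the two products of fields is nonnegative, by Griffiths' inequality. Its $L^1$ norm is thus a covariance of products of cube averages, which is exponentially small by Lemma \ref{lem:grad} i). Interpolation with $L^{5/2}$ gives the same in $L^2$. A truncated moment is a sum of tensor products, each of which contains such a covariance.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By (K1) and (H2) the limit satisfies the Osterwalder--Schrader axioms. Lemma \ref{lem:grad} i) gives a unique vacuum and a mass gap $m\geq\gamma$. In view of Theorem \ref{thm:abstract}, we only have to prove (P). Let $\theta$ be the reflection in $t=0$, and let $[F]\in\H$ be the vector of a polynomial $F$ in the field at positive times.

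{\em Step 1: Euclidean polynomials.} Let $F$ be a real polynomial whose test functions have compact support in $t>1$. Then $[F]=e^{-H}\psi$, and these $\psi$ are dense in the real subspace of $\H$. On the lattice put $B=\Ex[F\,|\,\ph|_{t=1}]$. Let $B^{(\tau)}$ be the expectation of $F$ given the field on both planes $t=1$ and $t=\tau$, where $\tau=\ell/4$ or $\tau=\ell/2+1$. Lemma \ref{lem:grad} iii), with $s=0$ and the field at $t=1$ fixed, gives
\[
\|B^{(\tau)}-B\|^2=\Ex\Cov\big(F,B^{(\tau)}\,\big|\,\ph|_{t=1}\big)\leq C\ell^{-2}\|F\|^2 .
\]
We now use the Markov property of the lattice measure. The choice $\tau=\ell/2+1$, together with reflection in $t=1$, shows that $\|B\|\to\|\psi\|$. The choice $\tau=\ell/4$ shows that $\Ex[\theta B\cdot B]\to\|e^{-H}\psi\|^2$. With (\ref{eq:wickbound}), it also shows that $\Ex[(B-F)\wick{\ph^{\otimes k}}]\to0$ in $L^2(S^k)$. The function $\Ex[F\wick{\ph^{\otimes k}}]$ is a sum of products of truncated moments, each of which involves a field of $F$. By Lemma \ref{lem:limit} it converges in $L^2(S^k)$.

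Apply Proposition \ref{prop:lattice} with $A=\theta B$ and pass to the limit. We get
\[
\|e^{-H}\psi\|^2\leq\delta\|\psi\|^2+C_\delta\|\psi\|\,\|\Xi^*e^{-H}\psi\|,\qquad
\Xi c=\sum_{k\leq n}\big[\sprod{c_k}{\wick{\ph^{\otimes k}}}\big],
\]
where $c_k\in L^2((\theta S)^k)$. The operator $\Xi$ is bounded by (\ref{eq:wickbound}), so the inequality holds for all real $\psi$. Take $\delta=\frac12e^{-2E}$. Since $H$ and $\Xi$ are real, $\Xi^*$ is bounded below on $\H_E$.

{\em Step 2: finitely many test functions.} With $Q=(0,2)\times(0,1)^2$, write $L^2((\theta S)^k)=\ell^2(\Z^{2k})\otimes L^2(Q^k)$. The matrix entries of $\Xi^*\Xi$ are integral operators. Their kernels are sums of tensor products of truncated moments, each of which connects the two words $X$ and $Y$. By Lemma \ref{lem:limit} their Hilbert--Schmidt norms decay exponentially in $d(X,Y)$. They also form a precompact set, because each factor depends only on relative positions and tends to zero at infinity. Schur's test now gives $\|\Xi(1-1\otimes\pi)\|\to0$ whenever finite rank orthogonal projections $\pi$ tend strongly to $1$.

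So $(1\otimes\pi)\Xi^*$ is bounded below on $\H_E$ for some $\pi$. We may take the range of $\pi$ to be spanned by smooth functions $f_i$, each of which, after relabelling the variables, has compact support in $0<t_1<\dots<t_k$.

{\em Step 3: real time.} For ordered times, $[\ph(z_1)\cdots\ph(z_k)]$ is the Fourier--Laplace transform of $\hat\phi(p_1)\cdots\hat\phi(p_k)\Omega$ \cite{OS}. Its time dependence is through the factor
\[
\exp\Big(-\sum_j(t_j-t_{j-1})q_j\Big),\qquad q_j=p_j^0+\dots+p_k^0,\quad t_0=0 .
\]
By the spectrum condition all $q_j$ are nonnegative on the support of this vector valued distribution, and on the support of every term in (\ref{eq:wick}). Integrate against $f_i$, and multiply by smooth cutoffs that equal $1$ on $q_j\geq-1/2$ and vanish on $q_j\leq-1$. The result is the Fourier transform of a Schwartz function $h_i$. The Euclidean Wick product smeared with spatial translates of $f_i$ thus gives the vector $\phi_X\Omega$. After an energy cutoff above $E$ and multiplication by a constant, the $h_i$ form a family as required in (P).
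\end{proof}

\appendix

\section{Localization Estimates}\label{sec:app}

Let $\mathcal W_b$ denote the truncated Wightman distribution of the fields in a set $b$. By (\ref{eq:wick}), for words $X$ and $Y$ of two families,
\begin{equation}\label{eq:gram}
\sprod{\phi_X\Omega}{e^{itH}\phi'_Y\Omega}=\sum_\pi\Big(\bigotimes_{b\in\pi}\mathcal W_b\Big)(h_X^*\otimes h'_{Y,t}).
\end{equation}
The sum is over those partitions of the fields in which every block meets both $X$ and $Y$. The test functions are the obvious translates.

We use the cluster theorem for theories with a mass gap \cite{Ru,AHR,Jo}. It says that if the arguments of a Schwartz function are translated by vectors whose spatial parts have diameter $D$, and whose time components are at most a small multiple of $D$, then the value of $\mathcal W_b$ on it is $O(D^{-\infty})$. The constants are Schwartz seminorms of the function.

Let $D_\pi$ be the largest diameter of a block of $\pi$, so that $D_\pi\geq d(X,Y)$. Expand the test functions into rapidly convergent sums of tensor products, and use temperedness and translation invariance for the other blocks. We find:
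\begin{equation}\label{eq:decay}
\text{the term $\pi$ of (\ref{eq:gram}) is $O(D_\pi^{-\infty})$ for $D_\pi\geq C\langle t\rangle$.}
\end{equation}
At $t=0$ every term is uniformly bounded. Hence $\Phi^*\Phi'$ is local, and $\Phi$ is bounded.

\begin{proof}[Proof of Lemma \ref{lem:frame}]
For $k=0$ take the empty word. For $k\geq1$ choose $\tilde g\in C_0^\infty$ with $0\leq\tilde g\leq1$ and $\tilde gg_k=g_k$. Let $\Phi$ be given by (P) for an energy above $\supp\tilde g$. Put
\[
\tilde\Phi=\tilde g(H)\Phi,\qquad\Phi_k=g_k(H)\Phi,\qquad B_0=1-\tilde g(H)^2,\qquad B=B_0+\tilde\Phi\tilde\Phi^* .
\]
Then $B\geq1$ and $g_k(H)B=\Phi_k\tilde\Phi^*$. So $g_k(H)^2=\Phi_k\kappa_k\Phi_k^*$ with $\kappa_k=\tilde\Phi^*B^{-2}\tilde\Phi$.

The locality of $\kappa_k$ is a variant of Jaffard's lemma \cite{Ja}. For nonreal $\zeta$ in a bounded set, $\Gamma_\zeta=\tilde\Phi^*(B_0-\zeta)^{-1}\tilde\Phi$ is local, with constants polynomial in $|\operatorname{Im}\zeta|^{-1}$. The resolvent identity gives
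\[
(1+\Gamma_\zeta)^{-1}=1-\tilde\Phi^*(B-\zeta)^{-1}\tilde\Phi ,
\]
which has norm $O(|\operatorname{Im}\zeta|^{-1})$. The iterated commutators of $\Gamma_\zeta$ with the multiplication operator $d(\cdot,Y)$ are bounded, uniformly in $Y$. By Leibniz' rule, so are those of $(1+\Gamma_\zeta)^{-1}$. This matrix is therefore local, again with polynomial constants. The Helffer--Sj\"ostrand formula for $B^{-2}$ shows that $\kappa_k$ is local. The last claim of the lemma follows from (\ref{eq:decay}).
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:gen}]
Consider the matrix
\begin{equation}\label{eq:key}
(\Phi'^a)^*e^{itH}\Phi-\Phi'^*e^{itH}\Phi^a .
\end{equation}
Its entries are obtained from (\ref{eq:gram}) by applying an infinitesimal translation with weight $a(x_j)$ to every argument, of both words. Each $\mathcal W_b$ is translation invariant. So within a block we may subtract from $a$ its value at one point of the block, and the weights become $O(D_\pi\Lip a)$. For $t=0$ the matrix (\ref{eq:key}) is thus $O(\Lip a)$.

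Put $A=\sum_k\Phi_k^a\Psi_k$ and $\PP[a]=\frac12(A+A^*)$. Up to $O(\Lip a)$,
\[
A^*\Phi=\sum_k\Phi_k\kappa_k(\Phi_k^a)^*\Phi=\Phi^a,\qquad
\Phi_l^*A\Phi=(\Phi_l^a)^*\sum_k\Phi_k\Psi_k\Phi=\Phi_l^*\Phi^a .
\]
Applying $\sum_l\Phi_l\kappa_l$ to the second identity gives $A\Phi=\Phi^a+O(\Lip a)$. The commutator bounds follow from $H\Phi^a=(H\Phi)^a$ and its analogue for the momentum. Finally, $K$ acts on test functions as a sum of vector fields $x\partial_t+t\partial_x$. Hence $K\Phi-\Phi^{(x,0)}$ is a family, and is bounded. The other properties are evident from the definition.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:cut}]
The matrix $\hat\Phi'^*e^{it\hat H}\hat\Phi$ is given by (\ref{eq:gram}), restricted to the partitions whose blocks each lie in a single cell. This proves boundedness. If one of the two words is at distance $\rho/2$ or more from the boundaries, every omitted partition has $D_\pi\geq\rho/2$. By (\ref{eq:decay}) the matrices with and without hats then agree up to $O(\rho^{-\infty})$ in norm. This gives the second part of i).

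For the first part, write $e^{itH}\Phi1_\rho c=\sum_k\Phi_kc_k$ with $c_k=\Psi_ke^{itH}\Phi1_\rho c$. By Lemma \ref{lem:frame}, $c_k=1_{\rho/2}c_k+O(\rho^{-\infty})$. Hence the squared norm of $\sum_k\hat\Phi_kc_k-e^{it\hat H}\hat\Phi1_\rho c$ agrees up to $O(\rho^{-\infty})$ with the same expression without hats, which is zero.

Next we note that estimates for families can be applied cell by cell. Different sets of occupied cells give orthogonal subspaces of $\hat\H$. For a given set there are boundedly many ways to assign the points of a word to the cells. For each of them, $\hat\Phi$ is a rapidly convergent sum of tensor products of families. Lemma \ref{lem:gen} therefore gives
\begin{equation}\label{eq:cellwise}
\sum_I\PP[a]_I\,\hat\Phi=\widehat{\Phi^a}+O(\Lip a).
\end{equation}
To prove ii), write $\tau_t(\PP[a])\Phi=e^{itH}\sum_k\Phi_k^a\Psi_ke^{-itH}\Phi+O(\Lip a)$. Each $\Phi_k^a$ is a finite sum of families, composed with multiplication operators bounded by $\|a\|_\infty$. Apply i), then (\ref{eq:cellwise}), and then i) again.

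For iii), $\Phi'^*[A,e^{-itH}]\Phi$ equals the matrix (\ref{eq:key}) at time $-t$, up to $O(\Lip a)$. By (\ref{eq:cellwise}) the same holds with hats. In the omitted partitions the weights are $O(D_\pi\Lip a)$, so on $1_\rho$ the two matrices differ by $O(\rho^{-\infty}\Lip a)$. Take $\Phi'=\Phi_k$ and apply $\sum_k\Phi_k\kappa_k$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:symb}]
Let $\rho$ be a large multiple of $T$. A given word is annihilated by $1_\rho$ for only a fraction $O(\rho/R)=O(1/T)$ of the divisions. So the mean of $\|(1-1_\rho)\Psi_k\psi\|^2$ over the divisions is $O(1/T)\|\psi\|^2$. We may therefore drop $1_\rho$ in Lemma \ref{lem:cut} at the price of an error $O(T^{-1/2})$, after dividing iii) by $T\Lip a$. Since $(\tau_T-1)A=e^{iTH}[A,e^{-iTH}]$, this proves i) and ii) with the operators $\hat Y_\alpha$ and $\frac LT\sum_I((\tau_T-1)Y_\alpha)_I$ in place of the stated symbols.

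It remains to freeze $a=\alpha(\cdot/L)$ in each cell. Let $1_I$ project onto the words in $I$. By Lemma \ref{lem:gen}, replacing $a$ by $\alpha(y_I)$ changes $\PP[a]\Phi1_I$ by $O(R/L)$. For the increment, write $a$ as its affine approximation at $Ly_I$ plus a remainder $a^r$. Then $|a^r(x)|\leq C(x-Ly_I)^2/L^2$ and $\Lip a^r\leq C/L$. By Lemmas \ref{lem:frame} and \ref{lem:gen},
\[
\tfrac LT(\tau_T-1)\PP[a^r]\,\Phi1_I=\tfrac LT\,O(R^2/L^2+1/L)=O(1/T).
\]
The affine part contributes $\alpha_0'(y_I)P+\alpha_1'(y_I)V_T+O(1/T)$, by (\ref{eq:boost}) and $K=\PP[(x,0)]+O(1)$. This completes i) and ii).

Duhamel's formula and i) give $\J e^{is\cdot Y}-e^{is\cdot\mathsf y}\J=O(|s|T^{-1/2})$, which is the first part of iii). The symbols of $Y$ and $\dot Y$ commute up to $O(1/T)$, so $[Y,\dot Y]=O(T^{-1/2})$. A second use of Duhamel's formula gives
\[
\tfrac LT\big(e^{is\cdot(Y+\frac TL\dot Y)}-e^{is\cdot Y}\big)=ie^{is\cdot Y}s\cdot\dot Y+O(|s|^2T^{-1/2}).
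\]
Integration against $\hat F$ completes the proof.
\end{proof}

\end{document}
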